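\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\codim}{\mathrm{codim}\,}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Classification of Exceptional Curves and Cyclic Codes\\
Correcting Many Errors, and of Non-Polynomial\\
Exceptional APN Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The points of a curve in $t$-dimensional space over $\F_{2^n}$ are the
columns of a parity check matrix of a binary code. We call the curve
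exceptional if, for infinitely many $n$, the even-weight subcode corrects
$t$ errors, as the BCH code does. We prove that for $t\ge4$ every
exceptional curve, of any degree and genus, is equivalent to one that
defines a BCH or Goppa code. For every $t\ge3$ we find all sets of $t$
fixed exponents whose cyclic codes correct $t$ errors for infinitely many
$n$. We also show that, up to equivalence, the inverse function is the only
exceptional APN rational function that is not a polynomial. The main tool is
a general theorem on exponential sums: for a curve in dimension at least
three that cannot be simplified by an additive map, the monodromy group is
finite or is the full symplectic group.
\end{abstract}

\noindent\textit{Key words:} BCH code, Goppa code, APN function, monodromy
group.

\section{Introduction}

The binary cyclic code of length $2^n-1$ whose zeros have the exponents
\[
1,\ 3,\ 5,\ \ldots,\ 2t-1
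\]
corrects $t$ errors with at most $tn$ check bits. This is the BCH code.
Which other algebraic constructions do as well? For two exponents $1,d$,
Janwa, McGuire and Wilson \cite{JMW} conjectured that $d$ must be a Gold
number $2^m+1$ or a Kasami--Welch number $4^m-2^m+1$, and Hernando and
McGuire \cite{HM} completed the proof. Here we answer the question for any
number $t\ge3$ of exponents. For $t\ge4$ we answer it for all algebraic
curves.

Throughout, $\F$ is a finite field of characteristic $2$ and $k$ is its
algebraic closure. The letter $F$ denotes a finite extension of $\F$, with
$Q=2^n$ elements.

\subsection{Coding theory}

Let $C\subset\A^t$ be an absolutely irreducible curve over $\F$, with
$t\ge2$. The subsets of $C(F)$ of even size and sum zero form a binary
linear code of length $Q+O(\sqrt Q)$ with at most $tn+1$ check bits. We call
$C$ \textbf{exceptional} if, after a fixed finite set of points is deleted,
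this code has minimum distance at least $2t+2$ for infinitely many $F$.
These fields are called \emph{good}. An exceptional curve with
$Q+c\sqrt Q$ points, $c>0$, would improve on the extended BCH code.

The classical examples come from Goppa codes \cite{Goppa}. Let
$\sum m_PP$ be an effective divisor of degree $t$ on $\mathbb P^1$, defined
over $\F$. Consider the $t$ functions
\[
(x-P)^{-(2i-1)},\qquad 1\le i\le m_P,
\]
where $x^{2i-1}$ is used if $P=\infty$. Their span has a basis defined over
$\F$, and we call the curve parametrized by this basis a \textbf{Goppa
curve}. It is exceptional, since a codeword annihilates all functions with
poles bounded by $\sum2m_PP$, and these take arbitrary values at any $2t+1$
points. The divisor $t\cdot\infty$ gives the extended BCH code.

An \emph{isogeny} is an additive polynomial map $\Phi:\A^t\to\A^t$ with
finite kernel. \emph{Equivalence} of curves is the relation generated by
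$C\mapsto\Phi(C)+v$, where $v\in\F^t$ and $\Phi$ is an isogeny over $\F$
that permutes $\F^t$. Over any $F$ on which the isogenies remain bijective,
equivalent curves give the same code apart from a bounded number of
positions.

\begin{theorem}\label{curves}
For $t\ge4$, every exceptional curve in $\A^t$ is equivalent to a Goppa
curve, by isogenies that are bijective over all large good fields. The same
holds for $t=3$ if the curve has more than one geometric place at infinity.
\end{theorem}

Thus for $t\ge4$ the code of an exceptional curve has length $Q+O(1)$ and
exactly $tn+1$ check bits over large good fields. Positive genus gains
nothing.

Now let $D$ be a set of $t$ odd integers, positive or negative. Let $C_n^D$
be the cyclic code of length $2^n-1$ with zeros $\omega^d$ for $d\in D$,
where $\omega$ is a primitive element of $\F_{2^n}$.

\begin{theorem}\label{cyclic}
Let $t\ge3$. Then $C_n^D$ has minimum distance at least $2t+1$ for
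infinitely many $n$ if and only if $D$ is an odd integer multiple of
$\{1,3,\ldots,2t-1\}$ or, when $t=3$, of one of
\begin{equation}\label{list}
\{1,q+1,q^2+1\},\quad \{1,q+1,q^3+1\},\quad
\Bigl\{1,\frac{q^3+1}{q+1},\frac{q^5+1}{q+1}\Bigr\},\quad \{1,3,13\},
\end{equation}
where $q=2^m\ge2$.
\end{theorem}

The three infinite families go back to Kasami \cite{Kasami}; see also
Bracken and Helleseth \cite{BH}. The last triple is due to Zeng, Shan and Hu
\cite{ZSH}. Our contribution is that there are no others.

\subsection{Cryptography}

A function on $F$ is APN (almost perfect nonlinear) when no four distinct
points of its graph have sum zero. So a fixed function that is APN on
infinitely many $F$ has an exceptional graph in $\A^2$. Polynomials with
this property are the subject of a conjecture of Aubry, McGuire and Rodier
\cite{AMR}. The inverse function is APN for odd $n$, but it is not a fixed
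polynomial. Bartoli, Fatabbi and Ghiandoni \cite{BFG} began the study of
exceptional rational functions and excluded several classes. We determine
all those that are not polynomials.

\begin{theorem}\label{apn}
Let $f\in\F(x)$ not be a polynomial. Suppose that $f$ is APN on infinitely
many $F$, for some choice of values at its poles. Then
\[
f(x)=L_1\bigl(1/L_2(x)\bigr)+L_3(x),
\]
where each $L_i\in\F[x]$ is an additive polynomial plus a constant, and
$L_1,L_2$ permute $\F$.
\end{theorem}

\subsection{Summary of Paper}

Section 2 attaches a monodromy group $G\subset\Sp(V)$ to a curve and
expresses exceptionality by moments. Section 3 proves that for $t\ge3$ the
group $G$ is either $\Sp(V)$ or finite, which divides the proof into two
cases. Section 4 shows that the first case gives Goppa curves. Section 5
treats the second case and proves Theorems \ref{curves} and \ref{cyclic}.
Section 6 proves Theorem \ref{apn}.

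\section{Background}

\subsection{Reduced Curves}

Let $\widetilde C$ be the normalization of $C$. For $b\in k^t$ let
$\mathcal L_b$ be the rank one $\Ql$-sheaf on $\A^t$ defined by
$y^2+y=b\cdot x$, where $\ell$ is an odd prime. Let $\Lambda(C)$ be the
group of $b$ for which $\mathcal L_b$ is trivial on $\widetilde C$ over $k$.
It is constructible, and hence closed. We call $C$ \textbf{reduced} if
$\Lambda(C)=0$ and no nonzero translation preserves $C$.

\begin{lemma}\label{reduce}
Let $C$ be exceptional. There are exceptional curves $C_1,C_2$, isogenies
$\Phi,\Psi$ and a vector $v$, all over $\F$, such that
\begin{enumerate}
\item $x\mapsto\Phi(x)+v$ maps $C_1$ birationally onto $C$;
\item $C_1=\Psi^{-1}(C_2)$, and $\Psi$ permutes $F^t$ for every large good $F$;
\item $C_2$ is reduced.
\end{enumerate}
\end{lemma}

\pf If $b\in\Lambda(C)\cap F^t$, then $\Tr(b\cdot x)$ is constant on the
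smooth points of $C(F)$. If $\Lambda(C)$ were infinite, all sums of $t$
such points would lie in a set of size at most $Q^{t-1}$. Over a good field
about $Q^t/t!$ of these sums are distinct. So $\Lambda(C)$ is finite.

The compositum of the covers $y^2+y=b\cdot x$ with $b\in\Lambda(C)$ is a
connected commutative group killed by $2$ and defined over $\F$. It is
therefore a separable isogeny $\Phi:\A^t\to\A^t$. The components of
$\Phi^{-1}(C)$ are translates of one another, each birational to $C$. By
Lang's theorem some translate $C_1$ of a component is defined over $\F$,
with $C=\Phi(C_1)+v$ and $v\in\F^t$. Clearly $C_1$ is exceptional. Pullback
by $\Phi$ is surjective on the sheaves $\mathcal L_b$, with kernel
$\Lambda(C)$. Hence $\Lambda(C_1)=0$.

In particular $C_1$ is not a coset of a subgroup, so its group of
translations is finite. A nonzero $F$-rational translation would give words
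of weight $4$. Let $\Psi$ be the quotient by this group, and put
$C_2=\Psi(C_1)$. Then (2) holds, so $C_2$ is exceptional, and $C_2$ has no
nonzero translations. If $b\in\Lambda(C_2)$, then $\Psi^*\mathcal L_b$ is
trivial, so $\mathcal L_b$ comes from a character of $\ker\Psi$. Since
$\Psi^{-1}(C_2)$ is irreducible, that character is trivial. \eop

\subsection{Exponential Sums}

Let $C$ be reduced, let $\nu:\widetilde C\to\A^t$ be the natural map, and
put
\[
S(b)=\sum_{x\in\widetilde C(F)}(-1)^{\Tr(b\cdot\nu(x))},\qquad b\in F^t.
\]
For $b\ne0$ the Weil bound gives $S(b)=O(\sqrt Q)$.

We use the standard theory of weights, perverse sheaves and the Fourier
transform \cite{BBD,Deligne,Laumon}. The perverse sheaf $K=\nu_*\Ql[1]$ is
pure and geometrically simple, and so is its Fourier transform. On a dense
open set $U\subset\A^t$ that transform is the shift of a nonzero local
system $V$ with fibres $H^1_c(\widetilde C,\mathcal L_b)$ and Frobenius
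traces $-S(b)$. The fibre is the first cohomology of the Prym variety of the
double cover $y^2+y=b\cdot\nu(x)$. Thus $V$ is irreducible, symplectic and
pure of weight one.

Let $G\subset\Sp(V)$ be its geometric monodromy group. The identity
component $G^\circ$ is semisimple. Frobenius elements divided by $\sqrt Q$
lie in the normalizer of $G$ in $\Sp(V)$, in which $G$ has finite index.

Let $X_{2j}\subset\widetilde C^{2j}$ be defined by $\sum\nu(x_i)=0$. Let
$M_{2j}$ be the average of $(S(b)/\sqrt Q)^{2j}$ over $b\in U(F)$.
Orthogonality of characters gives, for $j\le t$,
\begin{equation}\label{count}
\#X_{2j}(F)=Q^{-t}\sum_bS(b)^{2j}=Q^{2j-t}+Q^j\bigl(M_{2j}+o(1)\bigr).
\end{equation}
The same formula holds if finitely many points of $C$ are deleted. Over a
good field the only solutions are then those whose coordinates agree in
pairs. There are $(2j-1)!!$ pairings. Hence, along the good fields of an
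exceptional curve,
\begin{equation}\label{moments}
M_{2j}\to(2j-1)!!\quad(j<t),\qquad M_{2t}\to(2t-1)!!-1.
\end{equation}

\subsection{Earlier Work and the Present Results}

Moments are a familiar way to identify monodromy groups. Larsen's
alternative \cite{Larsen} shows that $G$ is finite or $\Sp(V)$ if its fourth
moment is $3$. Forey, Fres\'an and Kowalski \cite{FFK} apply this to curves
known to be Sidon sets over $k$. An exceptional curve need not be one,
because $X_4$ may have further components that are not defined over $\F$.
Theorem \ref{big} below needs no such hypothesis.

For monomial curves with positive exponents, Katz and Tiep \cite{KT}
determined $G$ using the classification of finite simple groups. We need
their work only for $t=3$ in Theorem \ref{cyclic} and Proposition
\ref{three}. The table places our results.

\begin{center}
\begin{tabular}{|l|c|l|l|}
\hline
Curves & $t$ & Exceptional ones & Source\\
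\hline\hline
$(x,x^d)$, $d>0$ & $2$ & Gold, Kasami--Welch & \cite{JMW,Jedlicka,HM}\\
\hline
$(x,f(x))$, $f\in\F(x)\setminus\F[x]$ & $2$ & Inverse & This paper\\
\hline
Monomial, positive exponents & $3$ & List (\ref{list}) & This paper\\
\hline
Several places at infinity & $3$ & Goppa & This paper\\
\hline
All curves & $\ge4$ & Goppa & This paper\\
\hline
\end{tabular}
\end{center}

We do not classify general curves for $t=2$, nor non-monomial curves with
one place at infinity for $t=3$. For the latter, Proposition \ref{three}
determines the leading exponents.

\section{Monodromy and the Casimir Element}

\begin{theorem}\label{big}
Let $C\subset\A^t$ be any reduced curve with $t\ge3$. Then $G$ is finite or
$G=\Sp(V)$.
\end{theorem}

If $G$ is infinite, its Casimir element acts on $V\otimes V$ and satisfies
the classical infinitesimal braid relation on $V^{\otimes3}$. We shall read
this element as a weighted correspondence between pairs of points of $C$
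with the same sum. A comparison of transcendence degrees will show that only
trivial correspondences can satisfy the relation.

\subsection{Sums of Points}

Let $\pi_j:\widetilde C^j\to\A^t$ be the sum map, and let $S_j$ be the
closure of its image. The differences of points of $C$ generate $\A^t$,
because $\Lambda(C)=0$. If $\dim S_{j+1}=\dim S_j$, these differences
preserve $S_j$, so $S_j=\A^t$. Hence $\dim S_j=j$ for $j\le t$.

For such $j$, let $\Delta_j$ be the geometric generic fibre of $\pi_j$ over
$S_j$. It is a finite set of $j$-tuples of independent generic points of
$C$. The Galois group of $k(S_j)$ permutes it transitively.

\begin{lemma}\label{independent}
Let $(x_1,x_2),(y_1,y_2)\in\Delta_2$ with $\{x_1,x_2\}\ne\{y_1,y_2\}$. Then
any two of the four points are independent over $k$, and the other two are
algebraic over them.
\end{lemma}

\pf The four points generate a field of transcendence degree $2$. By
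symmetry it is enough to show that $y_1$ is not algebraic over $k(x_1)$. If
it were, $x_2$ would be generic over $k(a)$, where $a=x_1+y_1$. Since
$x_2+a=y_2$ lies on $C$, translation by $a$ would preserve $C$. Then $a=0$,
contrary to the hypothesis. \eop

Call a perverse sheaf on $\A^t$ \emph{negligible} if its Fourier transform
vanishes at the generic point. Put $K_j=R\pi_{j!}\Ql[j]$, the $j$-fold
convolution of $K$. For $j\le t$ its generic stalk on $S_j$ is the
permutation module $\Ql[\Delta_j]$, and the generic stalk of its Fourier
transform is $V^{\otimes j}$, up to shifts.

\begin{lemma}\label{perverse}
Let $t\ge3$. Then $K_2$ and $K_3$ are perverse, and the following hold over
$k$.
\begin{enumerate}
\item A negligible composition factor of $K_3$ with support $S_3$ is the
constant sheaf on $\A^t$.
\item There is an exact sequence $0\to N\to K_2\to P\to0$ in which $N$ is
negligible and has support of dimension at most $1$. The sheaf $P$ is
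semisimple, with $\End(P)=\End_G(V\otimes V)$.
\item Every simple summand of $P$ has support $S_2$, apart from one
skyscraper sheaf at $0$, which corresponds to the invariant line in
$V\otimes V$.
\end{enumerate}
\end{lemma}

\pf Let $j\le t$. Since $\pi_j$ is affine, $K_j$ lies in perverse degrees
$\ge0$. The stalk of its Fourier transform at $b$ is
$R\Gamma_c(\widetilde C,\mathcal L_b)^{\otimes j}[j+t]$. This lies in degree
$-t$ when $b\ne0$, and in degrees $\le j-t\le0$ when $b=0$. So $K_j$ also
lies in perverse degrees $\le0$.

The weights of $K_j$ are at most $j$. Let $P_j$ be its largest quotient of
weight $j$, which is semisimple over $k$. Both $V^{\otimes j}$ and
$\Ql[\Delta_j]$ are pure. Hence the kernel of $K_j\to P_j$ is negligible and
vanishes at the generic point of $S_j$.

Suppose that the Fourier transform of a simple summand of $P_j$ has support
$Z$. It is a quotient of the transform of $K_j$, so the latter has nonzero
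cohomology in degree $-\dim Z$ at the generic point of $Z$. This forces
$Z=\A^t$ or $Z=\{0\}$. In the second case the summand is the constant sheaf,
and $j=t$. This proves (1), and also (2) with $P=P_2$.

In the same way, a summand of $P$ supported on a curve would require $H^1_c$
of the fibres of $\pi_2$ to be nonzero along that curve. But only finitely
many fibres are infinite. The multiplicity of a skyscraper at $a$ is at most
the number of one-dimensional components of $\pi_2^{-1}(a)$. Such a
component gives $C+a=C$, so $a=0$ and the component is the diagonal. This
proves (3). \eop

\subsection{Proof of Theorem \ref{big}}

Suppose that the Lie algebra $\mathfrak g$ of $G$ is nonzero. Take bases
$(E_a)$ and $(E^a)$ of $\mathfrak g$ that are dual under the trace form, and
put
\[
\Omega=\sum_aE_a\otimes E^a\in\End_G(V\otimes V).
\]
Write $\Omega_{ij}$ for its action on factors $i,j$ of $V^{\otimes3}$. Since
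$\Omega$ commutes with each $E_a\otimes1+1\otimes E_a$,
\begin{equation}\label{braid}
\Omega_{12}\Omega_{13}+\Omega_{12}\Omega_{23}
=\Omega_{13}\Omega_{12}+\Omega_{23}\Omega_{12}.
\end{equation}

\emph{Step 1: the relation holds on $\Ql[\Delta_3]$.}
By Lemma \ref{perverse}(2), $\Omega$ acts on $P$, and hence on its generic
stalk $\Ql[\Delta_2]$. It is given there by a Galois invariant matrix. Its
entry at a pair of elements of $\Delta_2$ depends only on the component of
$X_4$ of which that pair is a generic point.

Work with perverse sheaves supported on $S_3$, modulo those that are
negligible and have support of dimension at most $2$. Two exact functors are
defined on this quotient category: the generic stalk on $S_3$, and the
generic stalk of the Fourier transform.

The perverse cohomology sheaves of the convolution $N*K$ vanish in this
category, so $K_3\cong{}^pH^0(P*K)$ there. Thus $\Omega*1$ defines an
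endomorphism $\Omega_{12}$ of $K_3$. Permuting the factors gives
$\Omega_{13}$ and $\Omega_{23}$. On $V^{\otimes3}$ these are the operators
above. On $\Ql[\Delta_3]$, the operator $\Omega_{ij}$ applies the matrix
$\Omega$ to coordinates $i,j$ and leaves the other coordinate fixed.

Let $\Gamma=[\Omega_{12},\Omega_{13}+\Omega_{23}]$, an endomorphism of
$K_3$. By (\ref{braid}) its image is negligible. By Lemma
\ref{perverse}(1), it maps $\Ql[\Delta_3]$ into the line of Galois
invariants, and so it kills the invariant complement of that line. It also
kills the line, because it is a commutator of operators preserving the line.
So (\ref{braid}) holds on $\Ql[\Delta_3]$.

\emph{Step 2: the matrix $\Omega$ has only trivial entries.}
Suppose it has an entry $c\ne0$ on a component $Z$ for which the two pairs
are different as sets. Take $x=(x_1,x_2,x_3)\in\Delta_3$ and make two moves
along $Z$:
\[
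(x_1,x_3)\longmapsto(y_1,y_3),\qquad (y_1,x_2)\longmapsto(z_1,z_2).
\]
We apply (\ref{braid}) to $x$ and compare coefficients of
$z=(z_1,z_2,y_3)$, using Lemma \ref{independent}.
\begin{itemize}
\item In $\Omega_{12}\Omega_{13}x$ the coefficient is $c^2$. The
intermediate triple must have second coordinate $x_2$ and third coordinate
$y_3$, so there is only one.
\item Every triple in $\Omega_{12}\Omega_{23}x$ has third coordinate
algebraic over $k(x_2,x_3)$. This fails for $y_3$, because $x_1$ is
algebraic over $k(x_3,y_3)$. So the coefficient is $0$.
\item Every triple on the right side has its first or second coordinate
algebraic over $k(x_1,x_2)$. This fails for both $z_i$, because $y_1$ is
algebraic over $k(x_2,z_i)$ and $x_3$ is algebraic over $k(x_1,y_1)$. So the
coefficient is $0$.
\end{itemize}
We obtain $c^2=0$, a contradiction.

\emph{Step 3.}
Thus $\Omega$ acts on $\Ql[\Delta_2]$ as a combination of the identity and
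the interchange of factors. By Lemma \ref{perverse}(3), it acts on
$V\otimes V$ as a combination of these two maps and the projection onto the
invariant line. So $\Omega$ is invariant under $\Sp(V)$. Now $\mathfrak g$
is the smallest subspace of $\End(V)$ whose tensor square contains $\Omega$.
Hence $\mathfrak g$ is a nonzero ideal of $\mathfrak{sp}(V)$, and
$G=\Sp(V)$. \eop

\section{The Case $G=\Sp(V)$}

\begin{prop}\label{symplectic}
Let $C\subset\A^t$ be exceptional with $t\ge2$, and let $C_1,C_2,\Phi,\Psi$
satisfy the conclusions of Lemma \ref{reduce}. If $C_2$ has $G=\Sp(V)$, then
$C_2$ is a translate of the image of a Goppa curve under an isogeny that is
bijective on $k^t$. Moreover $\Phi$ permutes $F^t$ for every large good $F$.
\end{prop}

\pf Put $\dim V=2g$. By Deligne's theorem, $M_{2t}$ tends to the dimension
of the space of $\Sp(V)$-invariants in $V^{\otimes2t}$. This dimension is
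$(2t-1)!!$ when $g\ge t$. So (\ref{moments}) gives $g\le t-1$.

Let $\gamma$ be the genus of $\widetilde C_2$. For each geometric place $P$
at infinity, let $2m_P-1$ be the Swan conductor of $\mathcal L_b$ at $P$ for
general $b$. It is positive and odd. The Euler characteristic formula gives
\[
g=\gamma-1+\sum m_P .
\]
Reduce the polar parts of $b\cdot\nu(x)$ modulo expressions $y^2+y$, so that
only odd orders remain. This gives an additive map $k^t\to k^{\sum m_P}$,
which is algebraic up to a power of Frobenius. Its kernel is finite, since
$\Lambda(C_2)=0$ and a complete curve has finitely many unramified double
covers. Therefore
\[
t\le\sum m_P=g+1-\gamma\le t-\gamma .
\]
So $\gamma=0$ and $\sum m_P=t$. As $\mathbb P^1$ has no unramified double
cover, the map is bijective.

By partial fractions, $\nu$ is a constant plus an additive map applied to
the Goppa parametrization for $\sum m_PP$. This additive map is unique, and
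hence defined over $\F$. Its adjoint is the bijection just found, so it is
bijective too.

Now suppose that $\Phi(\lambda)=0$ with $0\ne\lambda\in F^t$. Put
$\mu=\Psi(\lambda)\ne0$. The number of $2t$-tuples on $\widetilde C_2(F)$
with sum $\mu$ is
\[
Q^{-t}\sum_b(-1)^{\Tr(b\cdot\mu)}S(b)^{2t}=Q^t(1+o(1)).
\]
Here the terms with $b\ne0$ contribute $o(Q^t)$, because $\Sp(V)$ has no
nontrivial character. The estimate is unchanged if finitely many points are
deleted. Lift one tuple to $C_1(F)$ and cancel repeated points in pairs. A
nonempty set remains, since $\lambda\ne0$. Its image on $C$ is a codeword of
weight at most $2t$, so $F$ is not good. \eop

\section{Main Result: The Case of Finite $G$}

\subsection{Preliminary Lemmata}

Let $C$ be reduced, with $G$ finite. Then the normalized Frobenius elements
have finite order. So the Prym varieties of Section 2.2 are supersingular
for all $b\in U$, including the generic point.

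\begin{lemma}\label{oneplace}
$C$ has exactly one geometric place at infinity.
\end{lemma}

\pf Let there be $s\ge1$ such places, and let $\widetilde C$ have $2$-rank
$r$. The general double cover is ramified at all $s$ places. By the
Deuring--Shafarevich formula its Prym variety has $2$-rank $r+s-1$, and this
must be $0$. \eop

This place is rational. Let $1/u$ be a local parameter there, defined over
$\F$, and let $f_1,\ldots,f_t$ be the coordinate functions. If two of their
pole orders have the same odd part, an operation
$f_i\mapsto f_i+cf_j^{2^a}$ lowers one of them. No $f_i$ can become
constant, since $\Lambda(C)=0$. So after an additive automorphism of $\A^t$
we have
\[
f_i=u^{2^{a_i}e_i}+\text{lower terms},
\]
with distinct positive odd $e_i$. We call these the \emph{leading
exponents}. Put
\[
S_0(b)=\sum_{u\in\F_{2^n}}(-1)^{\Tr(b_1u^{e_1}+\cdots+b_tu^{e_t})}.
\]
We now transfer our information from $S$ to $S_0$. The advantage is that
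$S_0$ is defined over $\F_2$, so we may take $n$ odd whatever $\F$ is.

\begin{lemma}\label{supersingular}
For $b$ in a dense open set, the curve $y^2+y=\sum b_iu^{e_i}$ is
supersingular. In particular $S_0(b)/2^{n/2}$ is an algebraic integer.
\end{lemma}

\pf Let $\beta_1,\ldots,\beta_t,T$ be indeterminates, and use the place
$T=\infty$ of $k(\beta,T)$. Take the generic double cover of $C$, with
coefficients $\beta_iT^{-2^{a_i}e_i}$. Give the function field of $C$ the
Gauss valuation for which $u/T$ has transcendental residue $\bar u$. The
residue field of the double cover is the function field of
\[
y^2+y=\sum\beta_i\bar u^{\,2^{a_i}e_i}.
\]
This curve has positive genus, so it occurs in the semistable reduction. The
covering involution acts as $-1$ on its Jacobian. That Jacobian is therefore
an isogeny factor of the reduction of the Prym variety, and is
supersingular. Replacing each term by its $2^{a_i}$-th root gives the
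generic member of the stated family. Supersingularity is preserved by
specialization. \eop

\begin{lemma}\label{inherit}
If $C$ is exceptional, the moments of $S_0$ satisfy (\ref{moments}) as $n$
tends to infinity through the primes.
\end{lemma}

\pf Let $X^0_{2j}\subset\A^{2j}$ be defined by $\sum_lu_l^{e_i}=0$ for
$1\le i\le t$. Formula (\ref{count}) applies to it, so its dimension is at
most $j$ for $j\le t$. By the Lang--Weil bound, it suffices to show that its
only $j$-dimensional geometric components defined over $\F_2$ are the
pairings.

Suppose that there is another. Order the coordinates of its generic point so
that the first $j$ are independent. Append the same $t-j$ new indeterminates
to each half. We get two points $\bar u,\bar u'$ of the generic fibre
$\overline\Delta$ of
\[
(u_1,\ldots,u_t)\longmapsto\Bigl(\sum_lu_l^{2^{a_i}e_i}\Bigr)_{1\le i\le t}.
\]
They are not permutations of each other, and $\F$ is algebraically closed in
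$\F(\bar u,\bar u')$. So some Galois automorphism $\bar\sigma$ fixes both
and acts on $k$ as the Frobenius of $\F$.

Consider the extension $\F(T)(C^t)$ of $\F(T)(\A^t)$ given by $\pi_t$. Give
it the Gauss valuation over $T=\infty$ for which the $t$ functions $u_l/T$
have independent residues. The residue extension is given by the displayed
map. Let $\Delta$ be the set of points of the generic fibre of $\pi_t$ that
induce this valuation. Reduction maps $\Delta$ onto $\overline\Delta$, and
the inertia group $I$ is transitive on each fibre of this map. Lift
$\bar\sigma$ to an element $\sigma$ of the decomposition group.

If an element of $I\sigma$ fixes two points of $\Delta$, then $\F$ is
algebraically closed in the field they generate over $\F$. These two points
must be permutations of each other. Otherwise, cancelling their common
coordinates gives an absolutely irreducible variety of codewords of weight
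at most $2t$, which has points over every large $F$.

The coordinates of $\bar u$ are distinct, so each element of $I\sigma$ fixes
at most one point above $\bar u$. As $I$ is transitive on those points, the
average number fixed is $1$. (This coset count is standard for exceptional
covers; see \cite{FGS}.) Hence $\sigma$ fixes a point above $\bar u$, and
likewise a point above $\bar u'$. These are not permutations of each other,
a contradiction. \eop

\subsection{Proof of Theorem \ref{curves}}

Take the reduced curve $C_2$ of Lemma \ref{reduce}. By Theorem \ref{big} and
Proposition \ref{symplectic}, we may assume that its group $G$ is finite.

Let $t\ge4$, let $n$ be a large prime, and put $y=S_0(b)^2/2^n$. Since $n$
is odd, Lemma \ref{supersingular} shows that $y$ is twice the square of an
integer, for all $b$ outside a proper closed set. So
$y\in\{0,2,8,18,32,\ldots\}$, and
\[
y(y-2)(y-8)(y-18)=y^4-28y^3+196y^2-288y\ \ge\ 0.
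\]
By Lemma \ref{inherit} the limiting average of this expression is at most
\[
105-28\cdot15+196\cdot3-288=-15.
\]
This contradiction proves the theorem for $t\ge4$.

Let $t=3$. We have $\Lambda(C_1)=0$, and the general double cover of $C_1$
is the pullback of that of $C_2$. By the projection formula its Prym variety
is isogenous to a product of Prym varieties for $C_2$, one for each
character of $\ker\Psi$. It is therefore supersingular. The proof of Lemma
\ref{oneplace} shows that $C_1$ has one place at infinity, and hence so has
$C$. \eop

\subsection{Three Exponents}

We need the following result of Katz and Tiep \cite[Section 11.2]{KT}.

\begin{theorem}[Katz--Tiep]\label{KTthm}
Let $d_1<\cdots<d_s$ be positive odd integers with greatest common divisor
$1$, where $s\ge3$. Suppose that the family of binary exponential sums of
$x^{d_s}+\sum_{i<s}b_ix^{d_i}$ has finite geometric monodromy group. Then
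one of the following holds, where $q$ is a power of $2$, the $r_i$ are
positive with greatest common divisor $1$, and $r=r_s$.
\begin{enumerate}
\item[(a)] Each $d_i$ is $q^{r_i}+1$, except that $d_1$ may be $1$. The
group is an extension $E.\Sigma$ of an irreducible extraspecial $2$-group
$E$. Here $\Sigma=\SU_r(q)$ if all $r_i$ are odd and
$\Sigma=\Omega^-_{2r}(q)$ otherwise, and $E/Z(E)$ is the natural module.
\item[(b)] Each $d_i$ is $(q^{r_i}+1)/(q+1)$ with $r_i$ odd.
\item[(c)] The exponents are $1,3,13$.
\end{enumerate}
\end{theorem}

We also recall some facts on quadratic forms. Let $q=2^m$ and
$\gcd(n,2m)=1$. Let $h(u)=\sum b_iu^{q^{r_i}+1}$ have degree $q^r+1$ over
$\F_{2^n}$. The radical of $\Tr\,h$ is $R\cap\F_{2^n}$, where
\[
R=\Bigl\{u\in k:\ \sum_i\bigl(b_iu^{q^{r_i}}+(b_iu)^{q^{-r_i}}\bigr)=0\Bigr\}.
\]
The radical has odd dimension $\rho$. The square of the exponential sum is
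$2^{n+\rho}$ if $\Tr\,h$ vanishes on the radical, and is $0$ otherwise. The
same holds after adding a linear term.

The space $R$ has dimension $2r$ over $\F_q$. It carries the $\F_q$-valued
quadratic form
\[
Y(u)=\sum_i\sum_{l=1}^{r_i}\bigl(b_iu^{q^{r_i}+1}\bigr)^{q^{-l}},
\]
whose polar form is the nondegenerate pairing of \cite{Poonen}. If all $r_i$
are odd, then $R$ is an $r$-dimensional Hermitian space over $\F_{q^2}$ with
norm $Y$. In that case $Y(u)\in\F_2$ for $u$ in the radical, and taking
traces gives $Y(u)=\Tr\,h(u)$.

\begin{prop}\label{three}
Let $C\subset\A^3$ be reduced and exceptional, with $G$ finite. Then its
leading exponents are a multiple of a triple in (\ref{list}).
\end{prop}

\pf Let $n$ be a large prime. Every fixed odd power map then permutes
$\F_{2^n}$. So we may divide the exponents by their greatest common divisor
and take the top coefficient to be $1$. By Lemma \ref{supersingular} the
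normalized traces are algebraic integers, so this family has finite
monodromy \cite[8.14]{ESDE}.

With $y$ as above, $y(y-2)(y-8)$ is nonnegative, and its limiting average is
$14-10\cdot3+16=0$. Choose a coset of the geometric monodromy group that
contains the Frobenius elements for infinitely many of our $n$. By
Chebotarev's theorem, every element of this coset has squared trace at most
$8$. We now apply Theorem \ref{KTthm}.

In case (a), suppose that $\Sigma=\Omega^-_{2r}(q)$ with $r\ge3$, or
$\Sigma=\SU_r(q)$ with $r\ge5$. Frobenius acts semilinearly on the natural
module. It preserves the $\F_2$-valued quadratic form, and hence preserves
the defining form up to a field automorphism. By Witt's theorem, $\Sigma$ is
transitive on quadruples consisting of two perpendicular hyperbolic pairs.
So some element $s$ of the coset fixes such a quadruple.

For $e\in E$, the squared trace of $es$ is either $0$ or the number of fixed
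vectors of $s$ on $E/Z(E)$. Its average over $E$ is $1$, so it is at least
$16$ for some $e$, a contradiction. Only the first two triples of
(\ref{list}) remain.

In case (b), substitute $x=u^{q+1}$ to obtain the Hermitian forms above.
Case (a), applied with a linear term added, shows that the geometric
monodromy on $R$ is $\SU_r(q)$. Suppose that $r\ge7$. As before, choose $s$
in the Frobenius coset fixing two perpendicular hyperbolic pairs. Let $W$ be
their span. The fixed vectors of $s$ in $W$ form a $4$-dimensional
$\F_2$-space on which $Y=0$.

The group $\SU(W^\perp)$ has three $s$-stable orbits on $W^\perp$: the zero
vector, the nonzero vectors of norm $0$, and the vectors of norm $1$. So the
sum of $(-1)^{Y(u)}$ over the fixed vectors in $W^\perp$ has average
$1+1-1=1$ on $\SU(W^\perp)s$. Since $Y$ is additive on the radical, some
element of this coset has $Y=0$ on all its fixed vectors. It gives $y\ge16$,
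a contradiction. Hence $r=5$, which is the third triple. Case (c) is the
fourth. \eop

\subsection{Proof of Theorem \ref{cyclic}}

Suppose that the distance is at least $2t+1$ for infinitely many $n$. The
greatest common divisor of $D$ is prime to $2^n-1$ for these $n$, since
there are no words of weight $2$. So we may divide by it. The closure $C$ of
the image of $x\mapsto(x^d)_{d\in D}$ is exceptional and has $\Lambda(C)=0$.
Its finite group of translations is stable under the scalings of $x$, and
hence is trivial. So $C$ is reduced.

If $G$ is finite, all exponents have the same sign by Lemma \ref{oneplace}.
Then $t=3$ by Section 5.2, and Proposition \ref{three} applies.

If $G=\Sp(V)$, the equality $\sum m_P=t$ in Section 4 gives
\[
D=\{-(2a-1),\ldots,-3,-1\}\cup\{1,3,\ldots,2(t-a)-1\}
\]
for some $0\le a\le t$. We must exclude $0<a<t$. Changing all signs if
necessary, assume $2\le a<t$. Consider
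\[
p(X)=X^{2t-1}+\sum_{a\le i<t-1}\alpha_iX^{2i+1}+\sum_{0\le i<a}\beta_iX^{2i}.
\]
Expanding $p'/p$ at $0$ and at $\infty$ shows that the $d$-th power sum of
the roots vanishes for every $d\in D$.

Two distinct roots impose independent linear conditions on
$\beta_0,\beta_1$. So the Galois group of $p$ over $k(\alpha,\beta)$ is
doubly transitive. The subfamily $X^{2t-1}+X^2+\beta_0$ has a transposition
as inertia at $\beta_0=0$. The group is therefore the full symmetric group.
By Chebotarev's theorem, some $p$ has $2t-1$ distinct nonzero roots in
$\F_{2^n}$ for every large $n$. This gives a word of weight $2t-1$, a
contradiction.

For the converse, the BCH case is classical and $\{1,3,13\}$ is treated in
\cite{ZSH} for odd $n$. We include the usual power moment argument for the
other triples, taking $\gcd(n,2m)=1$ and $n>3$.

For the first two, the radical has odd dimension at most $4$. For the third
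it has dimension at most $5$. If its dimension is $5$, the Hermitian form
restricts to a nondegenerate symmetric form of odd rank over $\F_2$. Such a
form is not alternating, so $Y\ne0$ on the radical and the sum vanishes.
Thus $S_0(b)^2\in\{0,2Q,8Q\}$ for all $b\ne0$.

Let $A_w$ be the number of ordered $w$-tuples of distinct points of the
curve with sum zero, the origin being allowed. Then
\[
\#X_2=Q,\qquad \#X_4=3Q^2-2Q+A_4,
\]
\[
\#X_6=15Q^3-30Q^2+16Q+(15Q-40)A_4+A_6.
\]
Only $b=0$ contributes to the sum of $S_0^2(S_0^2-2Q)(S_0^2-8Q)$. Evaluating
this sum by orthogonality gives $(5Q-40)A_4+A_6=0$. So $A_4=A_6=0$ and the
cyclic code has distance at least $7$. Finally, a fixed odd multiplier is
prime to $2^n-1$ for all large primes $n$. \eop

\section{Rational APN Functions}

We prove Theorem \ref{apn}. Theorem \ref{big} is not available for $t=2$, so
we use slopes instead, in the manner of Katz \cite{ESDE} and \v{S}uch
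\cite{Such}.

\subsection{Reduction}

The reduction of Lemma \ref{reduce} can be carried out among graphs. By
partial fractions, $f$ is an affine polynomial plus
$\sum L_\varphi(\varphi)$. Here the $L_\varphi$ are additive, and $\varphi$
runs over the odd powers of the functions $1/(x-P)$ and the odd powers of
$x$ other than $x$.

The monic greatest common left factor $L$ of the $L_\varphi$ is defined over
$\F$. So $f=L(f_1)$ plus an affine polynomial, and the graph of $f_1$ has
$\Lambda=0$. Dividing by the translations of this graph gives
$f_1=f_2\circ M$ plus an affine polynomial, with $M$ additive. The graph of
$f_2$ is reduced, and we may assume that $f_2$ has no affine part.

It is enough to prove that $G=\Sp(V)$ for this graph. Indeed, Proposition
\ref{symplectic} then gives $f_2=c/(x-P)^{2^a}$ with $P\in\F$, and shows
that $L$ permutes $\F$. So does $M$, by the proof of Lemma \ref{reduce}.

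The graph has at least two places at infinity, so $G$ is infinite by Lemma
\ref{oneplace}. Write the linear form as $bf_2(x)+cx$. Let $H$ be the
monodromy group of $V$ on the $c$-line over an algebraic closure of $k(b)$.
On this line $V$ is the Fourier transform of the rank one sheaf defined by
$bf_2$. So $H$ is irreducible. It is normal in $G$, and hence is infinite.

Let $d$ be the Swan conductor of $bf_2$ at $x=\infty$. Either $d=0$, or
$d\ge3$ is odd. Stationary phase \cite{Laumon}, \cite[Chapter 7]{ESDE} gives
the following.
\begin{itemize}
\item If $d=0$, then $V$ is lisse for $c\ne0$, with a transvection as local
monodromy at $0$. Its slopes at $\infty$ are at most $1$.
\item If $d\ge3$, then $V$ is lisse on $\A^1$ and has rank at least $4$. At
$\infty$ it has the slope $d/(d-1)$ with multiplicity $d-1$, and its other
slopes are at most $1$.
\end{itemize}

Let $J\subset H$ be the image of the ramification subgroup at $\infty$ whose
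invariants are the part of slope at most $1$. It is a finite $2$-group,
trivial if $d=0$. We write $\End_0$ for the endomorphisms of trace zero.

\begin{lemma}\label{slopes}
Let $W$ be an irreducible representation of $H$ that is lisse on $\A^1$.
Either $W$ is the character defined by $y^2+y=ac$ for some $a$, or $d\ge3$
and $\codim W^J\ge d-1$. No such character occurs in $\End_0(V)$.
\end{lemma}

\pf If all slopes of $W$ are at most $1$, its Fourier transform has generic
rank zero, so $W$ is one of these characters. Otherwise $W$ has a slope in
$(1,1+1/(d-1)]$. Since Swan conductors are integers, its multiplicity is at
least $d-1$.

If the character occurs in $\End_0(V)$, then $a\ne0$ and
$b(f_2(x+a)+f_2(x))$ defines a trivial double cover. Translation by $a$ then
permutes the finite poles, so $a\in k$. As $b$ is generic,
$f_2(x+a)+f_2(x)$ is constant. This is impossible for a reduced graph. \eop

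\subsection{Proof of Theorem \ref{apn}}

\emph{The group $H$ is primitive.}
Suppose it permutes several blocks of dimension $e$. Then $e\ge2$, because
$H^\circ$ is semisimple and nontrivial. A transvection preserves each block,
so the permutation representation $\Pi\subset\End(V)$ is lisse on $\A^1$.
Also $\codim V^J\ge e\cdot\codim\Pi^J$. This contradicts Lemma \ref{slopes}.

If $d=0$, the normal subgroup generated by transvections acts isotypically,
and hence irreducibly. An irreducible subgroup of $\Sp(V)$ generated by
transvections is Zariski dense, so $G=\Sp(V)$. It remains to exclude
$d\ge3$.

\emph{Every non-scalar normal subgroup of $H$ is irreducible.}
Otherwise $H$ preserves a factorization $V=W_1\otimes W_2$ with dimensions
$2\le w_1\le w_2$. One factor is orthogonal and the other symplectic, and
$H$ preserves both forms up to scalars. Put $p=(d-1)/(w_1w_2)$. Averaging
traces over $J$ and applying Cauchy--Schwarz gives
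$\dim\End(W_1)^J\ge w_1^2(1-p)^2$. Hence
\[
\codim\End(W_1)^J<2pw_1^2\le2(d-1).
\]
By Lemma \ref{slopes}, $\End_0(W_1)$ is irreducible. Transposition splits it
unless $W_1$ is symplectic of dimension $2$. In that case Lemma \ref{slopes}
gives $d=3$, and some element of $J$ is non-scalar on $W_1$. Its fixed space
on $V$ has codimension at least $w_2$, so $w_2=2$. The same argument now
applies to the orthogonal factor $W_2$, a contradiction.

\emph{The group $H^\circ$ is simple.}
Its $r$ simple factors are permuted transitively by $H$, and $V$ is a tensor
product of $r$ self-dual factors of the same type. As $V$ is symplectic, $r$
is odd. If $r>1$, the permutation representation is not a sum of quadratic
characters. By Lemma \ref{slopes} its $J$-invariants have codimension at
least $d-1\ge2$. Since $J$ is a $2$-group, this gives $r\ge5$, and also
$d-1<r$.

An element of $J$ that moves the factors has trace of absolute value at most
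$\frac12\dim V$. Its fixed space therefore has codimension at least
$\frac14\dim V\ge2^{r-2}>r$. This contradicts $\codim V^J=d-1$.

\emph{The fourth moment.}
Now $G^\circ=H^\circ$ is simple and irreducible. Along a subsequence of the
good fields, $M_4$ tends to an average of fourth moments of cosets
$G^\circ s$. Each of these is a sum of nonnegative terms, one for each
$s$-stable isotypic component of $V\otimes V$. A component of multiplicity
one contributes $1$.

If $s$ acts by an inner automorphism, the moment is at least $3$, since
$\dim V\ge4$. Otherwise the highest weight $\lambda$ of $V$ is fixed by a
nontrivial diagram automorphism. As $V$ is symplectic, $G^\circ$ then has
type $A_{4l+1}$ and the middle coefficient of $\lambda$ is odd. Let $\alpha$
be the middle simple root. The highest weights $0$, $2\lambda$ and
$2\lambda-\alpha$ are distinct and stable, and each occurs once in
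$V\otimes V$. Again the moment is at least $3$.

But (\ref{moments}) requires the limit to be $2$. So $d=0$, and the proof is
complete. \eop

\end{document}
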